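# Derived categories of Grassmannian flops and flips in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bondal–Orlov–Kawamata conjecture for every simple flop or flip whose exceptional divisor is a family of flag varieties $\mathrm{Fl}(k-1,k;N)$. This includes all simple flops of Kanemitsu's type $A^G$. The construction persists in the presence of a superpotential. It follows that the Calabi–Yau pairs of type $A^G$ are derived equivalent in every dimension, as conjectured by Kapustka and Rampazzo. These statements were previously known for $k=2$ and for $(k,N)=(3,5)$.

## 1. Introduction

We work over $\mathbb C$. Let $V$ be a vector space of dimension $N$, with $k\ge2$ and $N\ge 2k-1$. Consider

$$Y=\mathrm{Gr}(k,V)\xleftarrow{\ \pi\ }W=\mathrm{Fl}(k-1,k;V)\xrightarrow{\ \pi'\ }Y'=\mathrm{Gr}(k-1,V).$$

The fibres are $\mathbb P^{k-1}$ and $\mathbb P^{N-k}$. Dualising $V$ exchanges the two sides, so the inequality on $N$ is no restriction. Let $S$ and $S'$ be the duals of the tautological subbundles on $Y$ and $Y'$, and put $H=\det S\otimes\det S'$ on $W$.

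**Definition.** A *modification of type $(k,N)$* is a diagram $M\xleftarrow{f}\widetilde M\xrightarrow{f'}M'$ of smooth quasi-projective varieties such that:

- $f$ and $f'$ are blow-ups of smooth centres $C$ and $C'$, with the same exceptional divisor $E$;
- $C\leftarrow E\to C'$ is the twist of $Y\leftarrow W\to Y'$ by a principal $\mathrm{PGL}(V)$-bundle over a smooth variety $B$.

We have $f^*K_M=f'^*K_{M'}+(N-2k+1)E$. For $N=2k-1$ these are the simple flops of type $A^G_{2k-2}$ of [Kan]. For $N>2k-1$ they include all generalized Grassmannian flips of Dynkin type $A_{N-1}$ of [LX23]. The *local model*, in which $B$ is a point, is

$$X=\operatorname{Spec}_Y\bigoplus_{d\ge0}\pi_*H^d\ \longleftarrow\ \widetilde X=\operatorname{Tot}_W(H^{-1})\ \longrightarrow\ X'=\operatorname{Spec}_{Y'}\bigoplus_{d\ge0}\pi'_*H^d .$$

Both sides are small resolutions of $\operatorname{Spec}R$, where $R=\bigoplus_{d\geq0} H^0(W,H^d)$.

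Bondal–Orlov [BO] and Kawamata [Kaw] conjectured that flops induce derived equivalences and that flips induce fully faithful functors.

**Theorem A.** *For every modification of type $(k,N)$ there is a fully faithful exact functor*

$$\Phi\colon D^b(M')\to D^b(M),$$

*which is an equivalence if $N=2k-1$. It is the identity over $\widetilde M\setminus E$ and sends $\mathcal O_{M'}$ to $\mathcal O_M$. If $g\colon M\to M_0$ and $g'\colon M'\to M_0$ are morphisms of varieties with $gf=g'f'$, then $Rg_*\circ\Phi\cong Rg'_*$.*

A section $\sigma\in H^0(W,H)$ gives sections of $\pi_*H=S^\vee(2)$ and $\pi'_*H=\mathcal Q^\vee(2)$, where $\mathcal Q$ is the tautological quotient bundle on $Y'$. Let $Z\subset Y$ and $Z'\subset Y'$ be their zero schemes.

**Theorem B.** *Suppose that $Z$ and $Z'$ have the expected dimensions. They may be singular. Then there is a fully faithful exact functor $D^b(Z')\to D^b(Z)$, which is an equivalence if $N=2k-1$.*

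For $N=2k-1$, $k\ge3$ and general $\sigma$, the varieties $Z$ and $Z'$ are Calabi–Yau of dimension $k(k-2)$ and Picard rank one. Their derived equivalence is the type $A^G$ case of the conjecture of Kapustka and Rampazzo [KR20, Conjecture 2.6]. Rampazzo [Ra22] showed that they are not birational. We therefore obtain non-birational, derived equivalent Calabi–Yau manifolds of Picard rank one in dimensions $3,8,15,24,\dots$.

**Corollary C.** *Let $N=2k-1$. The noncommutative crepant resolutions $\Lambda$ and $\Lambda'$ of $R$ given by Kapranov's tilting bundles on $X$ and $X'$ are derived equivalent. Under the hypothesis of Theorem B, a single noncommutative Landau–Ginzburg model describes both zero loci:*

$$D^b(Z)\cong \operatorname{Dmod}_{\mathbb G_m}(\Lambda,\chi,\sigma)\cong D^b(Z').$$

Here the middle term is the derived factorization category of [Hi21], and $\chi$ is the identity character.

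### Previous results

To our knowledge, Theorems A and B were known only in the following cases.

- **$k=2$.** For $N=3$ this is the Mukai flop [Kaw, Na]. For general $N$ the flip is due to Leung and Xie [LX19], the zero loci were treated in [FKMR], and Rampazzo [Ra24] treated flag bundles.
- **$(k,N)=(3,5)$.** The Calabi–Yau threefolds are due to Kapustka and Rampazzo [KR19], and the ninefold flop to Morimura [Mo]; see [Ra20] for families. Donovan, Hara, Kapustka and Rampazzo [DHKR] gave a proof by tilting bundles and windows.

Apart from standard and Mukai flops, derived equivalence was known for only finitely many types of simple flop; see [DHKR, RX]. We do not treat the remaining types $C$, $D$ and $F_4$. For arbitrary K-inequalities, counterexamples to the embedding statement have recently been announced [ZZ].

### Method

Our use of a potential parallels that of Hirano [Hi21], whose theorem we apply in Corollary C. In that paper, a comparison of derived categories built from finitely many equivariant generators survives the addition of a potential pulled back from the affine base, and then yields statements about projective varieties. In Hirano's application to Pfaffians, and in [DHKR], the generators are vector bundles. Ours are complexes, obtained in two steps.

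1. We construct generators of $D^b(Y')$ from the Voronoi cell of a particular quadratic form (§3).
2. We resolve each generator along the fibres of $\pi$, in a Beilinson window centred according to its central character (§4).

Section 5 turns the resulting vanishing theorems into functors, with or without a potential. It uses the windows of [Se, HL, BFK] and subcategories of the kind introduced by Kuznetsov [Ku]. Collections indexed by polytopes go back to [ŠVdB, HLS, HLK], and the cyclic exchange in §3 is the one underlying Fonarev's staircase complexes [Fo].

Throughout, "generate" means under shifts, cones and direct summands.

## 2. Weights

Put

$$n=2k-1,\qquad \epsilon=N-n\ge0,\qquad m=N-k=k-1+\epsilon .$$

For a vector $\nu$, write $|\nu|$ for the sum of its entries and $\nu_I=\sum_{a\in I}\nu_a$. For $\nu\in\mathbb R^k$ and $I\subset\{1,\dots,k\}$, define

$$p_I(\nu)=\frac{2\,\#I}{n}|\nu|-\nu_I,\qquad \deg\nu=p_{\{1,\dots,k\}}(\nu)=\frac{|\nu|}{n}.$$

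Let $\gamma_a=(2,\dots,2,1,2,\dots,2)$, with the $1$ in position $a$. Then $p_I(\gamma_a)$ is $1$ if $a\in I$, and $0$ otherwise.

For $i,j\ge1$ with $i+j=k$, put

$$w_i=ij+\frac{\epsilon\, i(2j-1)}{n},\qquad \Delta_i=\Big(-\frac{w_i}2,\frac{w_i}2\Big].$$

Since $w_j-w_i=\epsilon(i-j)/n$,

$$w_j\ge w_i\quad\text{when } j\le i. \tag{1}$$

We use Bott's theorem in the following form. Let $\nu\in\mathbb Z^r$ be dominant, and apply the Schur functor $\Sigma^\nu$ to the dual tautological bundle on $\mathrm{Gr}(r,V)$. If the result has a nonzero section, then all $\nu_a\ge0$. If it has nonzero higher cohomology, then for some $1\le i\le r$,

$$\nu_a\ge -i\quad(a\le r-i),\qquad \nu_a\le-(N-r)-i\quad(a>r-i). \tag{2}$$

**Lemma 2.1.** *Suppose that $\nu$ satisfies (2) with $r=k$. If $i=k$, then $\deg\nu\le-k$. If $i<k$, put $j=k-i$, $J=\{1,\dots,j\}$ and $I=\{j+1,\dots,k\}$. Then*

$$p_J(\nu)\le-w_j\qquad\text{and}\qquad p_I(\nu)\ge w_i-i .$$

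*Proof.* If $i=k$, then $|\nu|\le-kN\le-kn$. Otherwise $\nu_I\le-i(m+i)$ and $\nu_J\ge-ij$, so

$$n\,p_J(\nu)=2j\nu_I-(2i-1)\nu_J\le-ij(2m+1)=-ij(n+2\epsilon)\le-nw_j,$$

$$n\,p_I(\nu)=2i\nu_J-(2j-1)\nu_I\ge i\big((2j-1)m-i\big)=n(w_i-i).\qquad\square$$

## 3. Generators from a Voronoi cell

Regard $\mathbb Z^{k-1}$ as a subset of $\mathbb Z^k$ by appending a zero. Let $\Omega$ be the set of dominant $\mu\in\mathbb Z^{k-1}$ such that

$$p_I(\mu)\in\Delta_{\#I}\quad\text{for all nonempty } I\subset\{1,\dots,k-1\}. \tag{3}$$

The region (3) is bounded, convex and invariant under permutations. Hence $\Omega$ is finite, and for $\mu\in\Omega$ every weight of $\Sigma^\mu\mathbb C^{k-1}$ satisfies (3). Also $0\in\Omega$.

**Proposition 3.1.** *The bundles $\Sigma^\mu S'$, for $\mu\in\Omega$, generate $D^b(Y')$.*

*Proof.* We deform Kapranov's collection. Put $r=k-1$ and $\rho=(\frac{r-1}2,\frac{r-3}2,\dots,-\frac{r-1}2)$, and let $\delta\in\mathbb R^r$ have all entries equal to $\frac1{2k}$. For $0\le c\le 2/n$, the form

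$$(x,y)_c=\sum_a x_ay_a-c\,|x|\,|y|$$

is positive definite, because $2/n<1/r$.

The group $\mathfrak S_r\ltimes N\mathbb Z^r$ acts, with finitely many orbits, on the vectors in $\rho+\mathbb Z^r$ whose entries are distinct modulo $N$. A *$c$-system* is a choice, in each orbit, of one decreasing vector $x$ that minimises $(x+\delta,x+\delta)_c$. To such an $x$ we attach the dominant weight $\mu=x-\rho$ and the bundle $\Sigma^\mu S'$.

Let $\mathbf 1_I$ be the indicator vector of a set $I$ of size $i$. Comparing $x$ with $x\pm N\mathbf 1_I$ shows that $(x+\delta,\mathbf 1_I)_c$ has absolute value at most $\frac N2 i(1-ci)$. Apply this to the first $i$ indices and to the last $i$ indices, and subtract $\rho$. For every weight $\eta$ of $\Sigma^\mu\mathbb C^r$ we get

$$-\tfrac12w_i(c)\le(\eta+\delta,\mathbf 1_I)_c\le\tfrac12w_i(c),\qquad w_i(c):=Ni(1-ci)-i(r-i). \tag{4}$$

*Step 1: every $c$-system is a strong exceptional collection.* There is exactly one $0$-system. It consists of all strictly decreasing vectors with entries in a fixed interval of length $N$, so it is a twist of Kapranov's full strong exceptional collection [Kap].

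Now let $c>0$. Suppose that $x=\mu+\rho$ and $x'=\mu'+\rho$ lie in a $c$-system and that $\operatorname{Ext}^{>0}(\Sigma^\mu S',\Sigma^{\mu'}S')\ne0$. Then some highest weight $\nu$ of $\operatorname{Hom}(\Sigma^\mu\mathbb C^r,\Sigma^{\mu'}\mathbb C^r)$ satisfies (2). Let $I$ consist of the last $i$ indices, and let $J$ be its complement. Then

$$(\nu,\mathbf 1_I)_c=(1-ci)\nu_I-ci\,\nu_J\le-(1-ci)\,i(N-r+i)+ci^2(r-i)=-w_i(c).$$

By (4), every weight of this Hom space pairs with $\mathbf 1_I$ to at least $-w_i(c)$, so equality holds. Since $0<ci<1$, all the inequalities in (2) are equalities.

Thus $\nu$ is a character of $\mathrm{GL}_{r-i}\times\mathrm{GL}_i$, and it occurs in the lowest eigenspace of the cocharacter $\mathbf 1_I$. That eigenspace is $\operatorname{Hom}(U,U')$, where $U$ and $U'$ are irreducible for this Levi subgroup, with highest weights $(\mu_{i+1},\dots,\mu_r,\mu_1,\dots,\mu_i)$ and $\mu'$. Schur's lemma gives $U'\cong U\otimes\nu$, that is,

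$$x'=(x_{i+1},\dots,x_r,\,x_1-N,\dots,x_i-N).$$

So $x$ and $x'$ are distinct members of one orbit, a contradiction.

A nonzero homomorphism $\Sigma^\mu S'\to\Sigma^{\mu'}S'$ requires a constituent $\nu$ with nonnegative entries. Hence either $|\mu'|>|\mu|$, or $\mu'=\mu$ and the map is a scalar. This proves Step 1.

*Step 2: if one $c$-system is full, then all $c$-systems are.* It suffices to change the representative of one orbit. The unchanged bundles generate an admissible subcategory with Verdier quotient $D^b(\mathrm{pt})$. The new bundle does not lie in this subcategory, because the classes of an exceptional collection are linearly independent in $K_0$. Its image is therefore nonzero, and so generates the quotient.

*Step 3.* For $c'$ close to $c$, every $c'$-system is a $c$-system, since only finitely many vectors compete for the minima. By Step 2, fullness is locally constant in $c$. It holds at $c=0$, hence at $c=2/n$.

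At $c=2/n$ we have $w_i(c)=w_i$ and

$$(\mu+\delta,\mathbf 1_I)_c=-p_I(\mu)+\frac{i}{2kn}.$$

Both $p_I(\mu)$ and $w_i/2$ lie in $\frac1{2n}\mathbb Z$, and $0<\frac i{2kn}<\frac1{2n}$. So (4) implies (3), and $\Omega$ contains a full collection. $\square$

## 4. Balanced resolutions and vanishing

Let $\mathbf S=\mathbb C^k$, and let $\mathbb P$ be the space of lines $\ell\subset\mathbf S$. On $\mathbb P$ we have the $\mathrm{GL}_k$-equivariant bundles $S'=\mathbf S/\ell$ and $H=\ell^{-1}\otimes(\det\mathbf S)^2$. Put

$$A=\bigoplus_{d\ge0}H^0(\mathbb P,H^d)=\mathbb C[v_1,\dots,v_k],$$

where $v_a$ has weight $\gamma_a$. Twisting by the frame bundle of $S$ turns $\mathbb P$ into $W$ and $\operatorname{Spec}A$ into $X$. It also turns representations of $\mathrm{GL}_k$ into bundles on $Y$. We use the same symbols before and after twisting.

For $\mu\in\Omega$, let $e(\mu)$ be the unique integer such that

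$$\theta_\mu:=\deg\mu+e(\mu)\in\big(\tfrac k2-1,\tfrac k2\big],$$

and put

$$F_\mu=\Sigma^\mu S'\otimes H^{e(\mu)}.$$

Beilinson's resolution of the diagonal is equivariant. So $F_\mu$ is represented on $\mathbb P$ by a bounded complex of sums of bundles $U\otimes H^u$, where $U$ is a representation and $0\le u\le k-1$. The centre of $\mathrm{GL}_k$ acts trivially on $\mathbb P$, so we may assume that it acts on every term by the same character as on $F_\mu$. The weights of $U$ then have degree $\theta_\mu-u$.

Let $T_\mu$ be the corresponding complex of graded free modules $U\otimes A(u)$, chosen minimal. It has the following three properties.

**(T1)** Every weight of the $d$-th graded piece of $T_\mu$ has $\deg=\theta_\mu+d$.

**(T2)** The weight of every generator of $T_\mu$ has $\deg\in(-\frac k2,\frac k2]$.

**(T3)** If $J$ is nonempty and $b\notin J$, then every weight of the cohomology of $T_\mu\otimes_A\mathbb C[v_b^{\pm1}]$ has $p_J\in\Delta_{\#J}$. Here the other variables act by zero.

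To see (T3), we may take $b=k$ by Weyl symmetry. The cohomology is then the sum over $d\in\mathbb Z$ of the fibres of $F_\mu\otimes H^d$ at the $k$-th coordinate point. Its weights are the weights of $\Sigma^\mu\mathbb C^{k-1}$ plus multiples of $\gamma_k$. Since $p_J(\gamma_k)=0$, the claim follows from (3).

**Lemma 4.1.** *Let $P$ be a bounded complex of finitely generated $\mathbb Q$-graded free modules over a polynomial ring in $i$ variables of degree one. Suppose that its cohomology has finite length.*

1. *If all generators have degree at most $u$, then the cohomology lies in degrees at most $u-i$.*
2. *If $P$ is minimal and nonzero, then the largest and smallest degrees of generators differ by at least $i$.*

*Proof.* The complex $P$ is quasi-isomorphic to its local cohomology at the origin. Up to shift, this is $P$ tensored with the top local cohomology of the ring, which lies in degrees $\le-i$. This proves the first claim. In a minimal complex, generators of smallest degree give nonzero cohomology classes, so the second claim follows. $\square$

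Fix a partition $\{1,\dots,k\}=I\sqcup J$ into nonempty sets of sizes $i$ and $j$. Write $v_I$ and $v_J$ for the two sets of variables. If $T$ is a torus-equivariant complex of free $A$-modules, then

$$T/(v_J)T=\bigoplus_q T^{J,q},$$

where $T^{J,q}$ is the complex of free $\mathbb C[v_I]$-modules spanned by the generators with $p_J=q$. We grade it by $p_I$.

The support of the cohomology of $T^{J,q}$ is closed and torus invariant. So either it lies in the origin or it contains a coordinate axis. By (T3) and Nakayama's lemma,

$$T_\mu^{J,q}\text{ has cohomology of finite length whenever } q\notin\Delta_j. \tag{5}$$

The same holds with $I$ and $J$ exchanged. The next lemma uses the centring in (T2) to carry half of the bounds (T3) to the origin.

**Lemma 4.2.** *If $j\le i$, then every generator of $T_\mu$ has $p_J\in\Delta_j$.*

*Proof.* Let $p_-,p_+$ be the smallest and largest values of $p_I$ on generators, and let $q_-,q_+$ be those of $p_J$. Recall that $p_I+p_J=\deg$ and $i\ge k/2$.

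Suppose that $q_-\le-w_j/2$. By (T2), the generators of $T_\mu^{J,q_-}$ have $p_I>-k/2-q_-$. So (5) and Lemma 4.1(2) give

$$p_++q_->i-k/2 .$$

Using (1), we get $p_+>-q_-\ge w_j/2\ge w_i/2$. Hence (5) and Lemma 4.1(2) also apply to $T_\mu^{I,p_+}$, whose generators have $p_J\le k/2-p_+$. This gives

$$p_++q_-\le k/2-j=i-k/2,$$

a contradiction.

Suppose that $q_+>w_j/2$. The generators of $T_\mu^{J,q_+}$ have $p_I\le k/2-q_+$, so in the same way

$$p_-+q_+\le k/2-i .$$

Thus $p_-\le-q_+<-w_i/2$. The generators of $T_\mu^{I,p_-}$ have $p_J>-k/2-p_-$, so

$$p_-+q_+>j-k/2=k/2-i,$$

again a contradiction. $\square$

**Proposition 4.3.** *Let $\mu,\mu'\in\Omega$, and let $L=\operatorname{Hom}_A(T_\mu,T_{\mu'})$, with graded pieces $L_d$. Then $R\Gamma(Y,L_d)=0$ for all $d<0$.*

*Proof.* Each $L_d$ is a bounded complex of representations of $\mathrm{GL}_k$, so it splits into its cohomology. Let $\nu$ be a highest weight of that cohomology. By (T1),

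$$\deg\nu=\theta_{\mu'}-\theta_\mu+d<0,$$

so $\Sigma^\nu S$ has no sections.

Suppose that it has higher cohomology. By (T2), all weights of $L$ have $\deg>-k$. Lemma 2.1 therefore gives a partition $I\sqcup J$ into nonempty sets with

$$q:=p_J(\nu)\le-w_j,\qquad p_I(\nu)\ge w_i-i. \tag{6}$$

*Case $j\le i$.* By Lemma 4.2, the generators of $L$ have $p_J>-w_j$. The variables have $p_J\ge0$, so all weights of $L$ have $p_J>-w_j$. This contradicts (6).

*Case $i<j$.* By Lemma 4.2 with $I$ and $J$ exchanged, the generators of $L$ have $p_I<w_i$. Let $P$ be the part of $L$ on which $p_J=q$. It is a bounded complex of finitely generated free $\mathbb C[v_I]$-modules. Its generators are generators of $L$ multiplied by monomials in $v_J$, so they also have $p_I<w_i$.

For $b\in I$, property (T3) shows that the cohomology of $L\otimes_A\mathbb C[v_b^{\pm1}]$ has $p_J>-w_j$. As in (5), the complex $L^{J,q'}$ therefore has cohomology of finite length for every $q'\le-w_j$. The $(v_J)$-adic filtration of $P$ is finite, and its quotients are sums of shifts of the complexes $L^{J,q'}$ with $q'\le q$. So $P$ has cohomology of finite length.

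By Lemma 4.1(1), this cohomology has $p_I<w_i-i$. But it contains the weight $\nu$, which contradicts (6). $\square$

The other side of the flip needs the following vanishing.

**Proposition 4.4.** *Let $\mu,\mu'\in\Omega$ and $d<0$. If $u:=e(\mu')-e(\mu)+d\ge0$, then*

$$R\Gamma\big(W,(\Sigma^\mu S')^\vee\otimes\Sigma^{\mu'}S'\otimes H^u\big)=0 .$$

*Proof.* Consider a summand $\Sigma^\alpha S'\otimes H^u$. It has highest weight $\xi=\alpha+u\gamma_k$, with $\xi_k=u$ and $\deg\xi=\theta_{\mu'}-\theta_\mu+d<0$. By (3), $p_K(\xi)<w_{\#K}$ for all nonempty $K\subset\{1,\dots,k-1\}$.

By Bott's theorem, its derived pushforward along $\pi$ is either zero or $\Sigma^\nu S[-t]$, where $0\le t\le k-1$ and

$$\nu=(\xi_1,\dots,\xi_{k-1-t},\ u-t,\ \xi_{k-t}+1,\dots,\xi_{k-1}+1).$$

Since $\deg\nu=\deg\xi<0$, the bundle $\Sigma^\nu S$ has no sections.

Suppose that $\nu$ satisfies (2). If $i>t$, then $u-t\le-m-i$, which contradicts $u\ge0$. So $i\le t$. Let $I$ consist of the last $i$ indices, and let $K=\{k-i,\dots,k-1\}$. Then

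$$p_I(\nu)=p_K(\xi)-i<w_i-i,$$

contrary to Lemma 2.1. $\square$

## 5. A criterion for blow-ups

Let $\widetilde M\to M$ be the blow-up of a smooth quasi-projective variety along a smooth centre $C$ of codimension $\kappa$. Let $\mathcal I$ be the ideal of $C$, let $\mathcal N$ be its normal bundle, and let $E$ be the exceptional divisor. Consider the smooth stack

$$\mathfrak M=\Big[\operatorname{Spec}_M\bigoplus_{d\in\mathbb Z}\mathcal I^dt^{-d}\ \Big/\ \mathbb G_m\Big],$$

where $\mathcal I^d=\mathcal O_M$ for $d\le0$ and $t$ has degree $-1$. It contains:

- the open substack $M=\{t\ne0\}$;
- the open substack $\widetilde M$, obtained by removing $C\times\mathbb A^1_t$;
- the divisor $\iota\colon\mathfrak N=\{t=0\}=[\mathcal N/\mathbb G_m]\hookrightarrow\mathfrak M$, whose ideal sheaf is $\mathcal O(1)$ and which meets $\widetilde M$ in $E$.

We treat two settings at once.

**(a)** $D(-)$ is the bounded derived category of coherent sheaves.

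**(b)** $M$ is the total space of a vector bundle on $C$, and $\sigma$ is a function that is linear on the fibres. A second copy of $\mathbb G_m$ scales the fibres. Now $D(-)$ is the derived category of factorizations of the pullback of $\sigma$, equivariant for this group, as in [Hi17, Hi21].

In setting (b), $\mathfrak M=[M\times\mathbb A^1/\mathbb G_m]$ has potential $t\sigma$, and we lift the scaling action so that it acts on $t$ alone. On $\mathfrak N$ and $E$ the potential vanishes and the scaling action is trivial. Hence $D(\mathfrak N)=D^b(\mathfrak N)$ and $D(E)=D^b(E)$ in both settings; compare [Hi17, Proposition 2.14]. In (b), the twist by the ideal of $\mathfrak N$ differs from the grading twist by an even shift. This affects none of the conditions below, and we suppress it.

Fix an interval of $\kappa$ consecutive integers. Let $\mathcal G\subset D^b(\mathfrak N)$ be generated by the objects $G(u)$, where $G$ is pulled back from $C$ and $u$ lies in the interval. By the projective bundle theorem, restriction $\mathcal G\to D^b(E)$ is an equivalence. Let $\beta$ be its inverse.

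The window theorem states that restriction is an equivalence

$$\{\widehat F\in D(\mathfrak M):\iota^*\widehat F\in\mathcal G\}\ \xrightarrow{\ \sim\ }\ D(\widetilde M). \tag{7}$$

See [HL, Theorem 2.10] for (a) and [BFK, §3] for (b). The window in [BFK] is defined by a condition on locally free representatives, and this gives essential surjectivity in (7). Full faithfulness holds on the whole left side of (7). Indeed, the local cohomology of a Hom complex along $C\times\mathbb A^1$ is filtered by its restriction to $C$ tensored with $\det\mathcal N\otimes\operatorname{Sym}\mathcal N\otimes\mathbb C[t]$, and this lies in negative degrees.

For $F\in D(\widetilde M)$, let $\widehat F$ be its lift under (7). Then $\iota^*\widehat F=\beta(F|_E)$.

**Proposition 5.1.** *Let $\mathcal A\subset D^b(E)$ be a thick subcategory, and put*

$$\mathcal C=\{F\in D(\widetilde M):F|_E\in\mathcal A\}.$$

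*Consider the following conditions.*

**(V)** *$R\mathrm{Hom}_{\mathfrak N}(\beta F,\beta F'(d))=0$ for all $F,F'\in\mathcal A$ and $d<0$.*

**(G)** *The subcategories $\beta\mathcal A(d)$, for $d\in\mathbb Z$, generate $D^b(\mathfrak N)$.*

*If (V) holds, the functor $\Theta\colon\mathcal C\to D(M)$, $F\mapsto\widehat F|_M$, is fully faithful. If (G) also holds, it is an equivalence.*

*Proof.* For $F,F'\in\mathcal C$, multiplication by $t$ gives triangles

$$R\mathrm{Hom}(\widehat F,\widehat F'(d+1))\to R\mathrm{Hom}(\widehat F,\widehat F'(d))\to R\mathrm{Hom}_{\mathfrak N}(\iota^*\widehat F,\iota^*\widehat F'(d)).$$

By (V), the first arrow is an isomorphism for every $d<0$. The colimit as $d\to-\infty$ is $R\mathrm{Hom}_M(\Theta F,\Theta F')$. By (7), the term $R\mathrm{Hom}(\widehat F,\widehat F')$ equals $R\mathrm{Hom}_{\widetilde M}(F,F')$. Thus $\Theta$ is fully faithful.

Now assume (G). The categories $\beta\mathcal A(d)$ are semiorthogonal and idempotent complete. Their triangulated hull is therefore thick, so it equals $D^b(\mathfrak N)$.

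Given $G\in D(M)$, pull it back to $\mathfrak M$ and twist. We obtain an object $G_1$ with $G_1|_M\cong G$ and

$$\iota^*G_1\in\langle\beta\mathcal A(-l),\dots,\beta\mathcal A(-1),\beta\mathcal A\rangle$$

for some $l\ge0$. If $l>0$, take a triangle $Q\to\iota^*G_1\to P$ with $Q\in\beta\mathcal A$ and $P\in\langle\beta\mathcal A(-l),\dots,\beta\mathcal A(-1)\rangle$. Let $G_2$ be the fibre of the adjoint morphism $G_1\to\iota_*P$. Then $G_2|_M\cong G$.

The fibre of $\iota^*\iota_*P\to P$ is $P(1)[1]$, so the octahedral axiom gives a triangle

$$P(1)\to\iota^*G_2\to Q .$$

We have thus lowered $l$ by one. When $l=0$, the object lies on the left side of (7). Its restriction to $\widetilde M$ is then an object of $\mathcal C$ that $\Theta$ sends to $G$. $\square$

## 6. Proofs of the main results

Take a modification of type $(k,N)$. The bundle $\mathcal O_E(-E)$ has degree one on both rulings, so étale locally on $B$ it is the pullback of $H$. The two normal bundles are therefore étale locally $X\times B$ and $X'\times B$. We use primes for the constructions of §5 applied to $M'$.

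### The common subcategory

For $\mu\in\Omega$, the bundle $\Sigma^\mu S'\otimes V^{\otimes|\mu|}$ is $\mathrm{PGL}(V)$-equivariant, where negative powers mean powers of $V^\vee$. It therefore defines a bundle on $E$. Let $\mathcal F_\mu$ be its tensor product with $\mathcal O_E(-e(\mu)E)$. Étale locally on $B$, this is a direct sum of copies of $F_\mu$.

Let $\mathcal A\subset D^b(E)$ be generated by the objects $\mathcal F_\mu\otimes G$, with $\mu\in\Omega$ and $G$ pulled back from $D^b(B)$. It defines one subcategory $\mathcal C\subset D(\widetilde M)$, which we use for both blow-ups.

For $M$, choose the interval $\{0,\dots,k-1\}$. In the local model we then have $\beta F_\mu=T_\mu$.

For $M'$ the codimension is $m+1$. For $\mu\in\Omega$ we have

$$-\deg\mu=p_{\{1,\dots,k-1\}}(\mu)\in\Delta_{k-1},\qquad w_{k-1}=(k-1)(1+\epsilon/n)\le m .$$

So the integers $e(\mu)$ lie among $m+1$ consecutive integers, and we choose these as our interval. In the local model, $\beta'F_\mu$ is then the pullback of $\Sigma^\mu S'$, with its grading twisted by $e(\mu)$.

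### Full faithfulness

In the local model, condition (V) for $X$ is Proposition 4.3.

For $X'$, put $u=e(\mu')-e(\mu)+d$. The complex $R\mathrm{Hom}(\beta'F_\mu,\beta'F_{\mu'}(d))$ vanishes if $u<0$, because the functions on $X'$ have nonnegative degree. If $u\ge0$, it is the complex in Proposition 4.4. So (V) holds for $X'$ too.

The functors $\beta$ and $\beta'$ commute with étale base change on $B$ and with tensoring by objects of $D^b(B)$. For general $B$, the relevant Hom complexes therefore have zero pushforward to $B$, as can be checked étale locally. Hence (V) holds on both sides.

Next we reduce (G) to the local model:

> (∗) If the objects $\beta F_\mu$, with their gradings forgotten, generate $D^b(X)$, then (G) holds for $M$. The same is true for $X'$ and $M'$.

To prove this, let $Q$ be a quasi-coherent complex on $\mathfrak N$ that is right orthogonal to every $\beta\mathcal A(d)$. Then every $R\mathcal Hom(\beta\mathcal F_\mu(d),Q)$ has zero pushforward to $B$. Restrict to an affine étale chart $U\to B$ that trivialises the family, and sum over $d$. The underlying complex of $Q$ on $X\times U$ is then right orthogonal to a generator, so it is zero. Thus the objects in question are compact generators of the quasi-coherent derived category. They therefore generate its subcategory of compact objects, which is $D^b(\mathfrak N)$. This proves (∗).

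Since $X'\to Y'$ is affine, Proposition 3.1 and (∗) give (G) for $M'$. By Proposition 5.1, $\Theta'$ is an equivalence and

$$\Phi=\Theta\circ\Theta'^{-1}\colon D(M')\to D(M)$$

is fully faithful, in both settings (a) and (b).

### Equivalence for flops

Let $\mathcal K$ be the pullback to $X$ of Kapranov's bundle $\bigoplus_\lambda\Sigma^\lambda S$, where $m\ge\lambda_1\ge\dots\ge\lambda_k\ge0$. It generates $D^b(X)$. All weights of $(\Sigma^\lambda S)^\vee\otimes\Sigma^{\lambda'}S\otimes\pi_*H^d$ have entries at least $-m$, so these bundles have no higher cohomology by (2). Hence $\mathcal K$ is tilting. Put $\Lambda=\operatorname{End}\mathcal K$.

Now let $N=2k-1$. Then $K_W=H^{-k}$, and both $X$ and $X'$ are projective crepant resolutions of the Gorenstein cone $\operatorname{Spec}R$. We use the following standard criterion [DHKR, Proposition 2.5]: on such a resolution, a perfect complex with no self-extensions in nonzero degrees is a generator if and only if its endomorphism ring has finite global dimension.

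An isomorphism $V\cong V^\vee$ identifies $X'$ with $X$ as an abstract variety. So $X'$ has a corresponding tilting bundle $\mathcal K'$, and $\Lambda'=\operatorname{End}\mathcal K'$ has finite global dimension. Since $\Phi$ is fully faithful, the criterion shows that $\Phi(\mathcal K')$ generates $D^b(X)$.

In the local model, $\mathfrak M=[X\times\mathbb A^1/\mathbb G_m]$ projects onto $\mathfrak N$. This projection restricts to $\widetilde X\to W$ and to the quotient map $X\to\mathfrak N$. Hence $\Theta$ sends the pullback of $F_\mu$ to $T_\mu$, with its grading forgotten. Likewise $\Theta'$ sends it to the pullback of $\Sigma^\mu S'$. So

$$\Phi(\Sigma^\mu S')\cong T_\mu .$$

By Proposition 3.1, the bundles $\Sigma^\mu S'$ generate $\mathcal K'$. Hence the $T_\mu$ generate $\Phi(\mathcal K')$, and so they generate $D^b(X)$. By (∗), condition (G) holds for $M$ in every modification of type $(k,2k-1)$. Thus $\Phi$ is an equivalence, in both settings.

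### End of the proof of Theorem A

By construction, $\Phi$ is the identity over $\widetilde M\setminus E$.

Since $0\in\Omega$, the line bundle $\mathcal O_{\widetilde M}(-e(0)E)$ lies in $\mathcal C$. The integer $e(0)=\lfloor k/2\rfloor$ lies in both chosen intervals, so both lifts of this bundle are $\mathcal O(e(0))$. Thus $\Phi(\mathcal O_{M'})=\mathcal O_M$.

Finally, suppose that $gf=g'f'$. This map is constant on both rulings of $E$, hence on the fibres of $E\to B$. So the preimage of an open subset of $M_0$ is again a modification of type $(k,N)$, possibly with empty centres.

For $F\in\mathcal C$, the pushforward of $\widehat F(-e(0))$ to $M_0$ maps naturally to both $Rg_*\Theta F$ and $R(gf)_*F(e(0)E)$. Both maps are isomorphisms, by Proposition 5.1 and (7) applied over each affine open subset of $M_0$. The same holds for $M'$. Hence $Rg_*\Theta\cong Rg'_*\Theta'$. $\square$

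### Proof of Theorem B

The section $\sigma$ is a function on $X$ and on $X'$, linear on the fibres. The two functions, and the two scaling actions, agree on $\widetilde X$. Setting (b) therefore gives a fully faithful functor

$$\operatorname{Dcoh}_{\mathbb G_m}(X',\chi,\sigma)\to\operatorname{Dcoh}_{\mathbb G_m}(X,\chi,\sigma),$$

which is an equivalence if $N=2k-1$.

Derived Knörrer periodicity [Is, Sh, Hi17] states that the zero scheme of a regular section of a vector bundle on a smooth quasi-projective variety has derived category equivalent to the factorization category of the associated function on the dual bundle. It identifies the two categories above with $D^b(Z')$ and $D^b(Z)$. $\square$

### Proof of Corollary C

The algebras $\Lambda$ and $\Lambda'$ are noncommutative crepant resolutions of $R$ by [DHKR, Proposition 2.4]. They are derived equivalent because $\mathcal K$ and $\Phi(\mathcal K')$ are both tilting objects on $X$.

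The variety $X$ is smooth and proper over $\operatorname{Spec}R$, the tilting bundle $\mathcal K$ is $\mathbb G_m$-equivariant, and $\Lambda$ has finite global dimension. Hirano's theorem [Hi21, Theorem 1.2] therefore gives

$$\operatorname{Dcoh}_{\mathbb G_m}(X,\chi,\sigma)\cong\operatorname{Dmod}_{\mathbb G_m}(\Lambda,\chi,\sigma).$$

Combine this with the proof of Theorem B. $\square$

## References

[BFK] M. Ballard, D. Favero, L. Katzarkov, *Variation of geometric invariant theory quotients and derived categories*, J. reine angew. Math. 746 (2019).

[BO] A. Bondal, D. Orlov, *Derived categories of coherent sheaves*, Proc. ICM 2002, Vol. II.

[DHKR] W. Donovan, W. Hara, M. Kapustka, M. Rampazzo, *Window categories for a simple 9-fold flop of Grassmannian type*, arXiv:2510.06184.

[FKMR] E. Fatighenti, M. Kapustka, G. Mongardi, M. Rampazzo, *The generalized roof F(1,2,n): Hodge structures and derived categories*, Algebr. Represent. Theory (2023).

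[Fo] A. Fonarev, *Minimal Lefschetz decompositions of the derived categories for Grassmannians*, Izv. Math. 77 (2013).

[Hi17] Y. Hirano, *Derived Knörrer periodicity and Orlov's theorem for gauged Landau–Ginzburg models*, Compos. Math. 153 (2017).

[Hi21] Y. Hirano, *Equivariant tilting modules, Pfaffian varieties and noncommutative matrix factorizations*, SIGMA 17 (2021), 055; arXiv:2009.12785.

[HL] D. Halpern-Leistner, *The derived category of a GIT quotient*, J. Amer. Math. Soc. 28 (2015).

[HLK] D. Halpern-Leistner, K. Kemboi, *Full exceptional collections of vector bundles on rank-two linear GIT quotients*, arXiv:2202.12876.

[HLS] D. Halpern-Leistner, S. Sam, *Combinatorial constructions of derived equivalences*, J. Amer. Math. Soc. 33 (2020).

[Is] M. U. Isik, *Equivalence of the derived category of a variety with a singularity category*, Int. Math. Res. Not. (2013).

[Kan] A. Kanemitsu, *Mukai pairs and simple K-equivalence*, Math. Z. 302 (2022).

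[Kap] M. Kapranov, *On the derived categories of coherent sheaves on some homogeneous spaces*, Invent. Math. 92 (1988).

[Kaw] Y. Kawamata, *D-equivalence and K-equivalence*, J. Differential Geom. 61 (2002).

[KR19] M. Kapustka, M. Rampazzo, *Torelli problem for Calabi–Yau threefolds with GLSM description*, Commun. Number Theory Phys. 13 (2019).

[KR20] M. Kapustka, M. Rampazzo, *Mukai duality via roofs of projective bundles*, arXiv:2001.06385.

[Ku] A. Kuznetsov, *Lefschetz decompositions and categorical resolutions of singularities*, Selecta Math. 13 (2008).

[LX19] N. C. Leung, Y. Xie, *DK conjecture for some K-inequivalences from Grassmannians*, arXiv:1911.07715.

[LX23] N. C. Leung, Y. Xie, *On derived categories of generalized Grassmannian flips*, arXiv:2309.11136.

[Mo] H. Morimura, *Derived equivalences for the flops of type $C_2$ and $A_4^G$ via mutation of semiorthogonal decomposition*, arXiv:1812.06413.

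[Na] Y. Namikawa, *Mukai flops and derived categories*, J. reine angew. Math. 560 (2003).

[Ra20] M. Rampazzo, *Calabi–Yau fibrations, simple K-equivalence and mutations*, arXiv:2006.06330.

[Ra22] M. Rampazzo, *New counterexamples to the birational Torelli theorem for Calabi–Yau manifolds*, arXiv:2211.03702.

[Ra24] M. Rampazzo, *Fano fibrations and DK conjecture for relative Grassmann flips*, arXiv:2403.10393.

[RX] M. Rampazzo, Y. Xie, *Derived equivalence for the simple flop of type $D_5$*, arXiv:2410.20446.

[Se] E. Segal, *Equivalences between GIT quotients of Landau–Ginzburg B-models*, Comm. Math. Phys. 304 (2011).

[Sh] I. Shipman, *A geometric approach to Orlov's theorem*, Compos. Math. 148 (2012).

[ŠVdB] Š. Špenko, M. Van den Bergh, *Non-commutative resolutions of quotient singularities for reductive groups*, Invent. Math. 210 (2017).

[ZZ] N. Zhang, S. Zhang, *Counterexamples to the inequality part of the DK conjecture in every dimension at least three*, arXiv:2612.01502.
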